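\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Grad}{(G_{\mathrm{rad}})}
\DeclareMathOperator{\PV}{PV}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=0.2em}

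\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Du Val Singularities and Closed-String Mirror Symmetry\\ in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Groman has used relative symplectic cohomology to build a non-Archimedean mirror of a Lagrangian torus fibration on a symplectic Calabi--Yau four-manifold. Under geometric and topological assumptions on the singular fibers he embeds the Floer groups into reflexive polyvector fields, and leaves surjectivity in degree one open. We remove the topological assumptions and determine the Floer groups completely. The mirror has Du Val singularities, whose type over a singular value is that of the root system of $(-2)$-classes near the singular fiber. Relative symplectic cohomology is isomorphic, as a BV algebra, to the cohomology of polyvector fields on the minimal resolution. Under Groman's hypotheses the mirror is therefore smooth and his comparison is an isomorphism. The results apply to the hyperk\"ahler rotation of every elliptic K3 surface.
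\end{abstract}

\tableofcontents

\section{Introduction}

Let $\pi:M\to B$ be a Lagrangian torus fibration, with singular fibers, on a symplectic Calabi--Yau four-manifold. A compact set $Q\subset B$ determines a BV algebra
\[
 \cF^*(Q)=SH^*_M(K_Q;\Lambda),\qquad K_Q=\pi^{-1}(Q),
\]
over the Novikov field. In the non-Archimedean version \cite{KS} of the Strominger--Yau--Zaslow picture \cite{SYZ}, this algebra should be the cohomology of polyvector fields on the part of a mirror surface lying over $Q$.

Groman \cite{G} proves this over the regular locus. Under assumptions on the singular fibers he glues the spectra of the algebras $\cF^0(Q)$ to a normal Gorenstein surface $Y$, and embeds $\cF^*(Q)$ in the reflexive polyvector fields. Three questions remain: whether the embedding is onto in degree one, what singularities $Y$ has, and what happens for reducible fibers, which his main theorem excludes. We answer all three.

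\subsection{The main theorem}

We keep the standing hypotheses of \cite[\S1.1]{G}, and take $M$ connected. Thus $(M^4,\omega)$ is closed or geometrically of finite type, and $\pi$ is a proper map to a surface. Over a connected oriented open set $B_\reg$ its fibers are Lagrangian tori, and the trivialization of $K_M$ induced by these fibers extends over $M$. The residue field $\kk$ of $\Lambda$ has characteristic zero, and $|T^a|=e^{-a}$. We write $L$ for a regular fiber and $\cT$ for a tangent sheaf.

A \emph{Delzant disk} is a closed disk $P\subset B$ whose boundary is a locally convex Delzant polygon in $B_\reg$ with at least three edges. For an isolated singular value $s$, the conditions of \cite{G} are as follows.
\begin{itemize}[leftmargin=4em]
\item[$(G_\partial)$] $P$ is a Delzant disk whose only singular value is $s$. Near $\partial P$ the affine structure is conical, and its Euler field points out of $P$.
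\item[$\Grad$] The conical structure extends to $P\setminus\{s\}$, and the inward dilates of $P$ form a neighborhood basis of $s$.
\item[$(T)_j$] The map $H^j(K_P;\kk)\to H^j(L;\kk)$ is injective.
\end{itemize}
Let $\cP$ consist of the regular convex polytopes and the polygons satisfying $(G_\partial)$ and $\Grad$. Put $\PV^{[b]}_Y=(\wedge^b\cT_Y)^{**}$. Assuming $(T)_0$ and $(T)_1$, Groman constructs $p:Y^{\rm Berk}\to B$, affinoid domains $Y_Q=\Sp\cF^0(Q)$ over the members $Q\in\cP$, and BV homomorphisms
\[
 \Sigma_Q:\cF^*(Q)\longrightarrow\Gamma(Y_Q,\PV_Y^{[*]}).
\]
His main theorem \cite[Theorem~1.2]{G} assumes $(T)_2$ as well. It states that $\Sigma_Q$ is injective, with a cokernel of finite length concentrated in degree one.

The fiber class is null for the intersection form of $K_P$. We set
\[
 \cN_s=H_2(K_P;\bZ)/\bZ[L],\qquad
 \Phi_s=\{\alpha\in\cN_s:\alpha\cdot\alpha=-2\}.
\]
These do not depend on the polygon $P$ about $s$. Singular points of $Y$ are always counted over the algebraic closure of $\Lambda$.

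\begin{theorem}[Reconstruction at arbitrary conical fibers]\label{thm:main}
Suppose that the singular values are isolated and that each has a polygon satisfying $(G_\partial)$ and $\Grad$. Then $(T)_0$ and $(T)_1$ hold, so $Y$ and $\Sigma_Q$ are defined. Let $P\in\cP$ be a polygon about a singular value $s$.
\begin{enumerate}
\item The lattice $\cN_s$ is negative definite, and $Y$ has only Du Val singularities. The Dynkin diagrams of the singular points over $s$ are the connected components of the Dynkin diagram of $\Phi_s$.
\item Let $\widetilde Y\to Y$ be the minimal resolution and $\widetilde Y_Q$ the preimage of $Y_Q$. There are isomorphisms of graded BV algebras
\[
 \cF^*(Q)\simeq\bigoplus_{a+b=*}H^a\bigl(\widetilde Y_Q,\wedge^b\cT_{\widetilde Y}\bigr),\qquad Q\in\cP,
\]
which commute with restriction and turn $\Sigma_Q$ into the projection onto the terms with $a=0$. In particular $\Sigma_P$ is surjective in every degree. Its kernel lies in degree two and has dimension $\rk\Phi_s$.
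\item The following are equivalent: $Y$ is smooth over $s$; $\Sigma_P$ is an isomorphism; $\Phi_s$ is empty; $K_P$ contains no Lagrangian sphere. All four hold under $(T)_2$.
\end{enumerate}
\end{theorem}

So under the hypotheses of \cite[Theorem~1.2]{G} the mirror is smooth and the comparison is bijective in all degrees. Without $(T)_2$ we obtain, for example, the following.

\begin{corollary}[Elliptic K3 surfaces]\label{cor:K3}
Let $\pi:M\to\mathbb P^1$ be any elliptic K3 surface, and let $\omega$ be the real part of a holomorphic symplectic form. Then Theorem~\ref{thm:main} applies, and $\widetilde Y$ is a rigid analytic K3 surface. The mirror $Y$ is smooth over fibers of type $I_1$ and $II$. Over any other singular fiber it has exactly one singular point, of the following type:
\[
\begin{array}{c|ccccccc}
\text{fiber}&I_n&III&IV&I_n^*&IV^*&III^*&II^*\\\hline
\text{singularity}&A_{n-1}&A_1&A_2&D_{n+4}&E_6&E_7&E_8
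\end{array}
\]
\end{corollary}

\subsection{Reconstruction without conicity}

The smooth surface $\widetilde Y$ is constructed directly, and it exists under a weaker hypothesis. The singular values need not be isolated, and no conical structure is required.

\begin{theorem}[Smooth mirrors]\label{thm:convex}
Suppose that $B\setminus B_\reg$ is contained in the interiors of a locally finite family of disjoint Delzant disks. There is a smooth rigid analytic surface $Y'$ with a nowhere-vanishing two-form and a continuous proper surjection $p':Y'^{\rm Berk}\to B$, which agrees with the regular mirror outside the interiors of the disks.

Let $Q$ be a finite union of these disks and of regular convex polytopes missing their interiors, and let $Y'_Q$ be the domain over $Q$. There is a multiplicative spectral sequence
\begin{equation}\label{eq:ss}
 E_2^{a,b}=H^a(Y'_Q,\wedge^b\cT_{Y'})\ \Longrightarrow\ \cF^{a+b}(Q).
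\end{equation}
If $M$ is closed and $b_1(M)=0$, then $Y'$ is proper and $H^1(Y',\cO)=0$, so $Y'$ is a K3 surface.
\end{theorem}

Some hypothesis of convexity is needed for the affinoid description in Theorem~\ref{thm:main}; see Remark~\ref{rem:limits}.

Besides \cite{G}, the closest earlier work is that of Groman and Varolg\"unes \cite{GV} on symplectic cluster manifolds. They compute the degree-zero mirror $xy=(1+u)^k$ of a fiber with $k$ nodes, and observe that separating the nodes resolves its singularity \cite[\S1.2]{GV}. That observation is the model for Section~\ref{sec:resolution}. They also propose a spectral sequence like \eqref{eq:ss} as the route to higher degrees, and leave multiple nodes open \cite[\S1.3.3]{GV}. Yuan \cite{Yuan} treats the $A_n$ case by family Floer theory. For the Weinstein mirrors of log Calabi--Yau surfaces, Hacking and Keating prove homological mirror symmetry and match $(-2)$-curves with Lagrangian spheres \cite{HK1,HK2}; see also Lekili \cite{Lek} on wrapped Floer cohomology and Kodaira fibers. Theorem~\ref{thm:main} is a closed-string counterpart of this picture inside an arbitrary ambient manifold.

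\subsection{Idea of the proof}

\paragraph{Changing the fibration.}
The algebra $\cF^*(P)$ depends on $K_P$, but not on how its interior is fibered. Collapsing the boundary of $K_P$ gives a symplectic Looijenga pair, which is almost toric by a theorem of Li, Min and Ning \cite{LMN2}. We can therefore refiber $K_P$ with simple nodal fibers. Groman's basis of functions forces the mirror of one node to be the smooth model of \cite[\S8]{KS}, whatever the ambient corrections are. The mirror of the new fibration is then a crepant resolution of $Y_P$, and Varolg\"unes' descent theorem computes $\cF^*(P)$ from it.

\paragraph{Finding the singularities.}
A Dehn twist in the interior of $K_P$ acts almost trivially on the Floer cohomology of the boundary, and by a reflection on $H^2(K_P)$. A class in its $(-1)$-eigenspace therefore cannot be killed by a Floer differential. This produces at least $\rk\Phi_s$ exceptional curves. Conversely, tropicalizing line bundles embeds the lattice of exceptional curves isometrically and primitively in $\cN_s$. Together these facts identify the two root systems.

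\subsection{Organization of the paper}

Section~\ref{sec:background} states the results we import. These include all the Floer-theoretic analysis. Section~\ref{sec:atf} changes the fibration, and Section~\ref{sec:node} computes the nodal chart and proves Theorem~\ref{thm:convex}. Section~\ref{sec:resolution} constructs the resolution and computes $\cF^*(P)$. Sections~\ref{sec:twists} and~\ref{sec:curves} bound the exceptional lattice from below and from above. Section~\ref{sec:global} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:K3}.

\section{Background}\label{sec:background}

We write $A_Q=\cF^0(Q)$, and use $o(1)$ for an element of norm less than one.

\subsection{Marked charts and polygons}\label{subsec:charts}

For a regular convex polytope $Q$, possibly a segment or a point, \cite[Theorems~4.1 and~4.2]{G} identify $\cF^*(Q)$ isometrically with the BV algebra of polyvector fields on the torus domain $\mathrm{Log}^{-1}(Q)$. We call these identifications \emph{marked charts}. They commute with restriction and respect the tropical marking, which has the following consequence. In a marked chart, an integral affine function $a$ on $Q$ determines a monomial $\chi_a=T^cz^m$, multiplicative in $a$, with $-\log|\chi_a|=a\circ p$. The monomials defined by two marked charts satisfy
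\begin{equation}\label{eq:marking}
 \chi_a'=\chi_a\,(1+o(1)).
\end{equation}

Let $P$ be a Delzant disk with edges $e_i$ in cyclic order. Let $x_i$ be the primitive inward affine coordinate vanishing on $e_i$, and let $\ell_i$ be the affine length of $e_i$. Near $e_i$ there is a relation
\begin{equation}\label{eq:edge}
 x_{i-1}+x_{i+1}+n_ix_i=\ell_i,\qquad n_i\in\bZ .
\end{equation}
Put $m_i=\chi_{x_i}$, and write $\|\cdot\|_v$ for the Gauss norm at a vertex $v$. Elements $z_i\in A_P$ are \emph{edge lifts} if $\|z_i-m_i\|_v<1$ at the two vertices of $e_i$ and $\|z_i\|_v<1$ at all other vertices. Let $U_\partial$ be the regular mirror over $\partial P$.

\begin{theorem}[Groman]\label{thm:polygon}
Let $P$ satisfy $(G_\partial)$, $(T)_0$ and $(T)_1$.
\begin{enumerate}
\item $X_P=\Sp A_P$ is a normal affinoid surface, $\|f\|=\max_v\|f\|_v$ on $A_P$, and $A_P\simeq\Gamma(U_\partial,\cO)$ by restriction. Edge lifts exist. For any choice of them, the distinct monomials $z_i^az_{i+1}^b$ with $a,b\geq0$ form an orthonormal basis of $A_P$.
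\item Let $Q$ be obtained by moving every edge slightly inward. Restriction identifies $X_Q$ and the regular mirror over $P\setminus\inte Q$ with analytic domains of $X_P$. They cover $X_P$ and meet in the mirror over $\partial Q$.
\item The logarithmic volume form extends to a generator $\Omega$ of the canonical sheaf of $X_P$; let $\Pi$ be the dual bivector. Restriction gives $\Gamma(X_P,\PV^{[b]})\simeq\Gamma(U_\partial,\wedge^b\cT)$, and $\Sigma_P$ is thereby Floer restriction to $\partial P$.
\item $\cF^*(P)$ lies in degrees $0,1,2$, and $\Sigma_P$ is injective in degree one. There is a class $s_P$ with $\Sigma_P(s_P)=\Pi$. The BV operator kills every such class and kills $Z_P:=\ker\Sigma_P\subset\cF^2(P)$. If $X_P$ is smooth, then $\Sigma_P$ is an isomorphism.
\end{enumerate}
\end{theorem}

These are \cite[Theorems~5.5, 6, 7.1, 8.1 and Lemma~8.2]{G}; arbitrary edge lifts are treated after \cite[Lemma~7.2]{G}. The proof of the extension property in (iii) applies to any finite reflexive $A_P$-module. Indeed, such a module is the kernel of a matrix over $A_P=\Gamma(U_\partial,\cO)$, and affinoid localization is flat. So every section over $U_\partial$ of a reflexive coherent sheaf on $X_P$ extends uniquely to $X_P$.

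\begin{theorem}[{\cite[Theorem~9.5]{G}}]\label{thm:glue}
Suppose that the singular values are isolated and have polygons satisfying $(G_\partial)$, $\Grad$, $(T)_0$ and $(T)_1$. The regular mirror and the $X_P$ glue along the collars in Theorem~\ref{thm:polygon}\textup{(ii)} to a normal surface $Y$ with a volume form. The space $Y^{\rm Berk}$ is Hausdorff and without boundary, and there is a continuous proper surjection $p:Y^{\rm Berk}\to B$. For $Q\in\cP$ the domain over $Q$ is $\Sp A_Q$. Finite covers in $\cP$ give admissible covers, and the maps $\Sigma_Q$ commute with restriction.
\end{theorem}

\subsection{Novikov windows and descent}

Let $C_t(Q)$ be the subcomplex of Floer cochains for $K_Q$ of norm less than $e^t$. Put $C_{[r,t)}(Q)=C_t(Q)/C_r(Q)$, and define $\Lambda_{[r,t)}$ in the same way.

\begin{theorem}[Groman]\label{thm:windows}
Let $P$ be as in Theorem~\ref{thm:polygon}, and choose a small regular triangle $Q_v\subset P$ at each vertex $v$.
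\begin{enumerate}
\item For $r<t$ the map $H^3(C_r(P))\to H^3(C_t(P))$ is injective. The group $H^j(C_t(Q_v))$ is the open ball of radius $e^t$ in $\cF^j(Q_v)$.
\item For every finite window $I$, restriction $H^1(C_I(P))\to\bigoplus_vH^1(C_I(Q_v))$ is injective.
\item Let $P^-\subset\inte P^+$ be smooth locally convex domains with boundaries in the conical collar and transverse to the Euler field. For small $\delta>0$, the constant orbits define canonical injections
\[
 H^*(K_{P^\pm};\kk)\otimes\Lambda_{[0,\delta)}\longrightarrow H^*(C_{[0,\delta)}(P^\pm))
\]
which commute with restriction.
\end{enumerate}
\end{theorem}

For (i) see \cite[Lemma~4.7, Theorem~5.5 and Lemma~8.3]{G}. Part (ii) is Step~3 in the proof of \cite[Theorem~5.5]{G}, and (iii) is part of \cite[Theorems~2 and~3]{Gind}.

\begin{theorem}[Varolg\"unes {\cite{V1}, \cite[Theorems~3.5 and~4.1]{V2}}]\label{thm:descent}
Let finitely many compact sets $K_\alpha\subset M$ be preimages of compact sets under one smooth map $M\to\bR^k$ with Poisson commuting components. Then restriction from the Floer cochains of $\bigcup K_\alpha$ to the \v Cech complex is a quasi-isomorphism, which is multiplicative for the Thom--Whitney model. Hence there is a multiplicative spectral sequence
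\[
 E_2^{a,b}=\check H^a(\{K_\alpha\},SH^b_M)\Longrightarrow SH_M^{a+b}\bigl(\textstyle\bigcup K_\alpha\bigr).
\]
\end{theorem}

\subsection{Symplectic Looijenga pairs}

A \emph{symplectic Looijenga pair} is a closed connected symplectic four-manifold with a cycle $D$ of positively intersecting symplectic spheres dual to $c_1$. It is \emph{orthogonal} if the spheres meet symplectically orthogonally. This can always be arranged by a small isotopy of $D$ near its nodes.

\begin{theorem}[Li--Mak, Li--Min--Ning]\label{thm:pairs}
Let $(\bar K,D)$ be an orthogonal symplectic Looijenga pair.
\begin{enumerate}
\item It is deformation equivalent, and hence diffeomorphic, to a smooth complex rational surface with an anticanonical cycle \cite[Theorem~1.3]{LM}.
\item It has an almost toric fibration over a disk for which $D$ is the preimage of the boundary \cite[Theorem~5]{LMN2}.
\item If an oriented diffeomorphism to a second orthogonal pair matches the symplectic classes and the classes of the components of the cycles, then the two pairs are symplectomorphic \cite[Theorem~1.3]{LM}, \cite[Proposition~2.10]{LMN1}.
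\end{enumerate}
\end{theorem}

\section{Almost toric replacement}\label{sec:atf}

In this section $P$ is any Delzant disk. Nothing is assumed about the fibers over its interior.

\begin{theorem}[Replacement]\label{thm:replace}
There is an almost toric fibration $\pi':K_P\to P'$ over a disk which agrees with $\pi$ near $\partial K_P$. Its singular fibers are finite in number, and each has a single focus--focus point. Extended by $\pi$ over the rest of $M$, it satisfies the standing hypotheses and induces the same grading. Moreover, $P$ satisfies $(T)_0$ and $(T)_1$.
\end{theorem}

The space $K_P$ is a compact manifold with corners. It is connected, because $M$ and $\partial K_P$ are. Over each edge $e_i$ collapse the orbits of the circle action generated by $x_i$. By the Delzant condition this symplectic cut is a closed symplectic manifold $(\bar K,\bar\omega)$. It contains an orthogonal cycle $D=\sum D_i$ of spheres with
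\[
 D_i^2=n_i,\qquad \bar\omega(D_i)=\ell_i,\qquad \bar K\setminus D=\inte K_P .
\]
Near $D$, the wedge product of an oriented integral basis of the local torus action is a well-defined section of $\wedge^2_\bC T\bar K$ with a simple zero along $D$. Off $D$ it is the trivialization induced by the fibers, which extends over $\inte K_P$ by hypothesis. So $(\bar K,D)$ is an orthogonal symplectic Looijenga pair.

We must match the fibration supplied by Theorem~\ref{thm:pairs}(ii) with the given one.

\begin{lemma}\label{lem:match}
Let $\pi_0,\pi_1$ be Lagrangian fibrations with elliptic singularities on neighborhoods of $D$, each having $D$ as the preimage of the boundary of its base. After an affine identification of the bases, there is a Hamiltonian diffeomorphism $\psi$ of $\bar K$ which preserves $D$ and satisfies $\pi_1\psi=\pi_0$ near $D$.
\end{lemma}

\begin{proof}
The germ of either base along its boundary is determined by the numbers $(n_i,\ell_i)$. A fibration with elliptic singularities over such a collar is determined by its base, since the collar retracts onto a circle \cite{Sym,LS}. So there is a germ $\phi$ of a symplectomorphism along $D$, preserving each $D_i$, with $\pi_1\phi=\pi_0$. We may compose $\phi$ on the right with germs preserving the fibers of $\pi_0$, and on the left with Hamiltonian diffeomorphisms of $\bar K$ preserving $D$. It suffices to reduce $\phi$ to the identity by these operations.

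At a node of $D$ take toric Darboux coordinates $w=(w_1,w_2)$. The germs $t^{-1}\phi(tw)$ join $\phi$ to an element of the connected group $SL_2(\bR)\times SL_2(\bR)$. Thus $\phi$ is joined to the identity through germs preserving both axes. Cut off the generating Hamiltonians by a function of $|w|^2$; the resulting flow still preserves the axes. We may therefore assume that $\phi$ is the identity near the nodes.

On the cylinder obtained from $D_i$ by removing its two nodes, $\phi$ induces a compactly supported area-preserving map. Its action on the symplectic normal bundle is a map from the cylinder to $SL_2(\bR)$, equal to $1$ near the ends. Up to homotopy these data are classified by two integers: the twisting number, and the winding number along an arc joining the ends. Write $x=x_{i+1}$ and $y=x_i$, and consider the time-one flow of
\[
 g_1(x)+y\,g_2(x),
\]
where $g_1'$ and $g_2$ vanish near $x=0$ and equal integers $k_1,k_2$ near $x=\ell_i$. This germ preserves fibers, is the identity near the nodes, and has invariants $\pm k_1,\pm k_2$. So we may assume that all the invariants of $\phi$ vanish.

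The symplectic neighborhood theorem with parameters now joins $\phi$ to the identity through symplectic germs $\phi_t$ preserving $D$. This path is generated by closed one-forms, with classes in $H^1(D;\bR)=\bR$. We cancel these classes by composing with the fiber translations generated by one-forms $g(x)\,dx$ supported over the interior of one edge. The path is then generated by functions near $D$. Cutting them off away from $D$ gives a Hamiltonian isotopy of $\bar K$ which preserves $D$ and extends the path.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:replace}]
Take the fibration of Theorem~\ref{thm:pairs}(ii), and separate its focus--focus points by small nodal slides. Compose it with the map $\psi$ of Lemma~\ref{lem:match} and remove $D$. This gives $\pi'$.

It follows that $K_P$ is homotopy equivalent to a torus fiber with one two-cell attached for each singular fiber. This proves $(T)_0$ and $(T)_1$, and shows that $H^1(K_P,\partial K_P;\bZ)\simeq H_3(K_P;\bZ)=0$.

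The new regular locus is connected and oriented. The trivialization of $K_M$ induced by $\pi'$ extends across the isolated critical points in $K_P$, and agrees with the old one outside a compact subset of $\inte K_P$. The two differ by a class in $H^1(K_P,\partial K_P;\bZ)=0$.
\end{proof}

\section{The mirror of a nodal fiber}\label{sec:node}

Consider a singular value whose fiber has one focus--focus point. The affine structure near it is the plane with the open positive quadrant removed, and with the two rays glued by the shear $(x,y)\mapsto(-y,x+2y)$. For small $r>0$ let $\triangle_r$ be the region
\[
 x\geq-r,\qquad y\geq-r,\qquad x+y\leq r.
\]
The two pieces of the line $x+y=r$ glue to one straight edge $e_3$, so $\triangle_r$ is a triangle. Its invariants \eqref{eq:edge} are
\[
 (n_1,n_2,n_3)=(1,1,0),\qquad(\ell_1,\ell_2,\ell_3)=(3r,3r,2r).
\]
It satisfies $(G_\partial)$ and $\Grad$, and also $(T)_0$ and $(T)_1$ by Theorem~\ref{thm:replace}. The coordinate $x_3=r-x-y$ is invariant under the monodromy.

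\begin{theorem}[The nodal chart]\label{thm:node}
There are edge lifts for which
\[
 A_{\triangle_r}=\Lambda\langle z_1,z_2,z_3\rangle\big/\bigl(z_3(z_1z_2-T^{2r})-T^{3r}\bigr).
\]
In particular $z_3$ is a unit, $X_{\triangle_r}$ is smooth, and $\Pic X_{\triangle_r}=0$.
\end{theorem}

\begin{proof}
\emph{Step 1. A normal form.}
Start with any edge lifts. At each vertex one of them is small, so $\kappa=\|z_1z_2z_3\|<1$. Expansion in the orthonormal basis gives
\[
 z_1z_2z_3=c+\sum_iz_i\phi_i(z_i)+g_1z_2z_3+g_2z_3z_1+g_3z_1z_2 .
\]
Here $c\in\Lambda$, each $\phi_i$ is a series in one variable, each $g_i$ is a series in the two lifts other than $z_i$, and all have norm at most $\kappa$. Put $\epsilon=\max\|g_i\|$. The elements $z_i'=z_i-g_i$ are again edge lifts, and
\[
 \Bigl\|z_1'z_2'z_3'-c-\sum_iz_i'\phi_i(z_i')\Bigr\|\leq\kappa\epsilon .
\]
So for the new lifts $\epsilon$ is replaced by at most $\kappa\epsilon$, while $c$ and $\phi_i$ change by at most $\kappa\epsilon$. The iteration converges to edge lifts with
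\begin{equation}\label{eq:normal}
 z_1z_2z_3=c+z_1\phi_1(z_1)+z_2\phi_2(z_2)+z_3\phi_3(z_3).
\end{equation}
Put $\epsilon_i=\|\phi_i\|<1$ and $G_i=c+z_i\phi_i(z_i)$.

\medskip\noindent
\emph{Step 2. The constraint from an edge.}
Let $\{i,j,k\}=\{1,2,3\}$. We claim that
\begin{equation}\label{eq:dichotomy}
 \max(\|G_i\|,e^{-\ell_i})>\epsilon_j\epsilon_k
 \quad\Longrightarrow\quad
 G_i=T^{\ell_i}\bigl(z_i^{1-n_i}+o(1)\bigr).
\end{equation}
Work in a marked chart over $e_i$. There $z_i=m_i(1+o(1))$ is a unit of absolute value one, and $m_jm_k=T^{\ell_i}m_i^{-n_i}$. Put
\[
 u=z_j-\phi_k(z_k)/z_i,\qquad v=z_k-\phi_j(z_j)/z_i .
\]
Then \eqref{eq:normal} becomes
\begin{equation}\label{eq:uv}
 z_iuv=G_i+\phi_j(z_j)\phi_k(z_k)/z_i .
\end{equation}
Parametrize $e_i$ by $t=x_j\in[0,\ell_i]$, and write $|\cdot|_t$ for the multiplicative Gauss norm. At $t=0$ we have $u=m_j+o(1)$. So $m_j$ occurs in the Laurent series of $u$ with a coefficient $1+o(1)$. The convex function $\log|u|_t$ is therefore at least $-t$, with equality near $t=0$. Likewise $\log|v|_t\geq t-\ell_i$, with equality near $t=\ell_i$. Hence $|uv|_t\geq e^{-\ell_i}$.

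Also $|G_i|_t=\|G_i\|$ for all $t$, since $z_i$ has the same reduction as $m_i$. Under the hypothesis of \eqref{eq:dichotomy}, equation \eqref{eq:uv} now gives $\|G_i\|>\epsilon_j\epsilon_k$, and then $|uv|_t=\|G_i\|$ for all $t$. Two convex functions with constant sum are affine. So $\log|u|_t=-t$ and $\log|v|_t=t-\ell_i$ on the whole edge. At an interior point, every other Laurent term of $u$ is then strictly smaller than $m_j$, and similarly for $v$. At such a point
\[
 G_i=m_im_jm_k(1+o(1))=T^{\ell_i}z_i^{1-n_i}(1+o(1)).
\]
Since $|\cdot|_t$ computes the norm of any series in $z_i$, this proves the claim.

\medskip\noindent
\emph{Step 3. Solving the constraints.}
By \eqref{eq:dichotomy}, in all cases $\epsilon_i\leq\|G_i\|\leq\max(e^{-\ell_i},\epsilon_j\epsilon_k)$. Taking $i=1,2$ and using $\epsilon_3<1$ gives $\epsilon_1,\epsilon_2\leq e^{-3r}$. The hypothesis of \eqref{eq:dichotomy} therefore holds for all three edges. We obtain
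\[
 c=T^{3r}(1+o(1)),\qquad \epsilon_1,\epsilon_2<e^{-3r},\qquad \phi_3=T^{2r}(1+o(1)).
\]
Thus \eqref{eq:normal} reads $z_3(z_1z_2-T^{2r}w)=T^{3r}w'$, with $w,w'\in A_{\triangle_r}$ of the form $1+o(1)$. Replacing $z_1$ by $z_1/w$ and $z_3$ by $z_3w/w'$ gives the stated relation. Modulo this relation, every element of the Tate algebra is a series in the monomials not divisible by $z_1z_2z_3$. These map to an orthonormal basis, so there are no further relations.

\medskip\noindent
\emph{Step 4. Line bundles.}
The presentation identifies $X_{\triangle_r}$ with the domain $|z_1z_2-T^{2r}|\geq e^{-3r}$ in the unit bidisk. In particular it is smooth. It meets the domain $|z_1z_2-T^{2r}|\leq e^{-3r}$ in a product of two annuli, with coordinates $z_1$ and $z_1z_2-T^{2r}$. Line bundles on a product of closed disks and annuli are trivial \cite[Theorem~3.25]{vdP}. A line bundle on $X_{\triangle_r}$ therefore extends to the bidisk, where it is trivial.
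\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Apply Theorem~\ref{thm:replace} to all the disks, and identify each new disk with the old one by a homeomorphism fixing a collar. The Floer groups of the compact sets in the statement are unchanged. Theorem~\ref{thm:glue} applies to the new fibration $\pi'$ and gives $p':Y'^{\rm Berk}\to B$. The surface $Y'$ is covered by regular domains and nodal charts, so it is smooth. By Theorem~\ref{thm:polygon}(iv), the Floer cohomology of a nodal triangle is its algebra of polyvector fields, just as for a regular polytope.

Cover $Q$ by disjoint nodal triangles and by finitely many regular convex polytopes contained in $Q$. Take the polytopes so small that any which meet lie in one affine chart, in which the triangles are also convex. Every nonempty intersection of two or more members is then a regular convex polytope. Each member is the zero set of a function on $B$ which is smooth on the regular locus and constant near the nodes. The pullbacks of these functions by $\pi'$ Poisson commute, so Theorem~\ref{thm:descent} applies. Its \v Cech complexes are those of $\wedge^b\cT_{Y'}$ for an affinoid cover of $Y'_Q$ with affinoid intersections. This gives \eqref{eq:ss}.

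If $M$ is closed, then $Y'^{\rm Berk}$ is compact, Hausdorff and without boundary, so $Y'$ is proper. Taking $Q=B$, the term $E_2^{1,0}=H^1(Y',\cO)$ injects into $\cF^1(B)=H^1(M;\Lambda)$.
\end{proof}

\section{The crepant resolution}\label{sec:resolution}

From now on we assume the hypotheses of Theorem~\ref{thm:main}. By Theorem~\ref{thm:replace}, the conditions $(T)_0$ and $(T)_1$ hold. Fix a polygon $P\in\cP$ about a singular value $s$. Choose small disjoint polygons about the other singular values, missing $P$, and apply Theorem~\ref{thm:convex} to the resulting family. Write
\[
 A=A_P,\qquad X=X_P,\qquad W=Y'_P .
\]
Floer restriction from $K_P$ to the members of a cover for $\pi'$ defines a morphism $\rho:W\to X$.

\begin{theorem}[Floer cohomology of a polygon]\label{thm:resolution}
The surface $X$ has Du Val singularities, and $\rho$ is its minimal resolution. The map $\Sigma_P$ is surjective, and there is an isomorphism of $A$-modules $Z_P\simeq H^1(W,\cT_W)$. The dimension of this module is the number of exceptional curves.

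Any such isomorphism, together with any lift $s_P$ of $\Pi$, determines an isomorphism of BV algebras $\cF^*(P)\simeq\bigoplus H^a(W,\wedge^b\cT_W)$.
\end{theorem}

\begin{proof}
\emph{Step 1. Properness.}
Choose $Q$ as in Theorem~\ref{thm:polygon}(ii), with $\pi=\pi'$ near the collar $P\setminus\inte Q$. Over this collar, $\rho$ is the embedding of that theorem. The part $W_Q$ of $W$ over $Q$ maps into $X_Q$, since the restrictions factor through $A_Q$. Hence, on Berkovich spaces, $\rho$ maps the open set $W\setminus W_Q$ isomorphically onto the open set $X\setminus X_Q$. Every remaining point of $W$ has a neighborhood which is open in $Y'$, and $Y'$ has no boundary. So $\rho$ has no relative boundary. Since $W$ is compact and Hausdorff, $\rho$ is proper. For the agreement with rigid analytic properness, see \cite{Tem}.

\medskip\noindent
\emph{Step 2. Crepancy.}
The surface $W$ is smooth and connected. By the identity theorem, the second arrow in
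\[
 A\longrightarrow\Gamma(W,\cO)\longrightarrow\Gamma(U_\partial,\cO)
\]
is injective. The composite is bijective, so $\rho_*\cO_W=\cO_X$. The union of the positive-dimensional fibers is a Zariski closed subset missing $W\setminus W_Q$. It therefore consists of finitely many proper curves, and $\rho$ is an isomorphism away from them.

The usual argument with divisors of functions on $X$ shows that the intersection matrix of these curves is negative definite. So some exceptional divisor is ample on every fiber. By the fibral criterion for ampleness and relative GAGA \cite{Con}, $\rho$ is the analytification of a projective resolution of $\operatorname{Spec}A$.

The form $\rho^*\Omega$ agrees with the volume form of $Y'$ over the collar, hence on the complement of the exceptional curves. The latter form has no zeros, so $\rho$ is crepant. Thus the singularities of $X$ are Du Val and $\rho$ is minimal.

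\medskip\noindent
\emph{Step 3. The spectral sequence.}
Du Val singularities are rational and $\wedge^2\cT_W\simeq\cO_W$. Hence $H^1(W,\cO_W)$ and $H^1(W,\wedge^2\cT_W)$ vanish. Coherent cohomology also vanishes above degree one, since the fibers have dimension at most one. For the minimal resolution of Du Val singularities in characteristic zero, $\rho_*\cT_W=\cT_X$, and $\dim H^1(W,\cT_W)$ is the number of exceptional curves \cite[\S1]{BW}.

So the only nonzero terms of \eqref{eq:ss} are $E_2^{0,b}=\Gamma(X,\PV^{[b]})$ and possibly $E_2^{1,1}$, and the spectral sequence degenerates. Its edge homomorphism is $\Sigma_P$, because both maps become Floer restriction on $U_\partial$. Thus $\Sigma_P$ is bijective in degree one, and there is an exact sequence
\[
 0\longrightarrow H^1(W,\cT_W)\longrightarrow\cF^2(P)\xrightarrow{\ \Sigma_P\ }A\Pi\longrightarrow0 .
\]
It is $A$-linear by multiplicativity of the spectral sequence.

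\medskip\noindent
\emph{Step 4. Products.}
Write $\cF^2(P)=As_P\oplus Z_P$. For $v,w\in\cF^1(P)$ let $\beta(v,w)$ be the component of $vw$ in $Z_P$. This is an alternating $A$-bilinear form, and we claim that it vanishes.

For degree reasons $vs_P=0$. Taking the bracket with $g\in A$ gives
\[
 v\,\{s_P,g\}=\pm\{v,g\}\,s_P .
\]
So $\beta$ factors through $\wedge^2F$, where $F$ is the quotient of $\cF^1(P)=\Gamma(X,\cT_X)$ by the submodule generated by the Hamiltonian vector fields of $\Pi$. The module $F$ is supported at the singular points.

At a geometric singular point, the completed local ring is defined by a weighted homogeneous polynomial $f$ in three variables with an isolated critical point. After subtracting a multiple of the Euler field, any derivation lifts to one which annihilates $f$. The partial derivatives $f_i$ form a regular sequence, so this lift is a combination of the fields $f_i\partial_j-f_j\partial_i$. Up to a unit, these are the Hamiltonian fields of the coordinates. Thus $F$ is locally cyclic, $\wedge^2F=0$, and $\beta=0$.

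It follows that $A\oplus\cF^1(P)\oplus As_P$ is a BV subalgebra, mapped isomorphically onto $\Gamma(X,\PV^{[*]})$. The whole algebra is its square-zero extension by the $A$-module $Z_P$. This module lies in degree two and is killed by the BV operator and by all classes of positive degree. By the vanishing in Step~3, the algebra $\bigoplus H^a(W,\wedge^b\cT_W)$ has the same description, with $H^1(W,\cT_W)$ in place of $Z_P$.
\end{proof}

\section{Lagrangian spheres and Dehn twists}\label{sec:twists}

The aim of this section is the following lower bound.

\begin{theorem}\label{thm:lower}
The lattice $\cN_s$ is negative definite, and $\dim_\Lambda Z_P\geq\rk\Phi_s$.
\end{theorem}

\subsection{Representing the roots}

Let $(\bar K,D)$ be the pair of Section~\ref{sec:atf}. Let $h_i>0$ be the affine distance from $e_i$ to the conical center, and put $\Xi=\sum h_i[D_i]$.

\begin{lemma}\label{lem:exact}
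The lattice $\cN_s$ is the orthogonal complement $D^\perp$ of the classes $[D_i]$ in $H_2(\bar K;\bZ)$. It is negative definite, and $[\bar\omega]$ is dual to $\Xi$.
\end{lemma}

\begin{proof}
We have $H_j(\bar K,\inte K_P)\simeq H^{4-j}(D)$, and the generator of $H^1(D)$ has boundary $\pm[L]$. The exact sequence of the pair therefore gives $\cN_s\simeq D^\perp$.

Evaluating \eqref{eq:edge} at the conical center gives $\Xi\cdot D_i=\ell_i$. So $\Xi^2=\sum h_i\ell_i>0$. Since $b^+(\bar K)=1$, the lattice $D^\perp$ is negative definite. Also $[\bar\omega]=\Xi+\gamma$ with $\gamma\in D^\perp\otimes\bR$. By $\Grad$ the affine area of $P\setminus\{s\}$ is $\frac12\sum h_i\ell_i$. Hence
\[
 \tfrac12(\Xi^2+\gamma^2)=\operatorname{vol}(K_P)\geq\tfrac12\Xi^2 ,
\]
which forces $\gamma=0$.
\end{proof}

\begin{lemma}\label{lem:spheres}
Put $k=\rk\Phi_s$. There are Lagrangian spheres $S_1,\dots,S_k\subset\inte K_P$ whose intersection matrix is nondegenerate.
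\end{lemma}

\begin{proof}
By Theorem~\ref{thm:pairs}(i), identify $(\bar K,D)$ smoothly with a complex Looijenga pair $(V,D)$. The period map is surjective \cite[Proposition~2.9]{GHK}. So we may choose the complex structure such that every line bundle with class in $D^\perp$ is trivial on $D$.

Let $\cL$ have class $\alpha\in\Phi_s$. Riemann--Roch gives $\chi(\cL(-D))=0$. If neither $\cL$ nor $\cL^{-1}$ had a section, then $H^0(\cL(-D))$ and $H^2(\cL(-D))$ would vanish, and hence so would $H^1(\cL(-D))$. The trivializing section of $\cL|_D$ would then lift to $\cL$, a contradiction. So one of $\pm\alpha$ is effective.

The divisor $\Xi$ has positive degree on every curve meeting $D$. An irreducible curve missing $D$ has class in $D^\perp$, so it is a $(-2)$-curve by adjunction. Hence $\Phi_s$ is spanned by the $(-2)$-curves in $V\setminus D$. These form ADE configurations, and there are $k$ of them.

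Contract them. The class $\Xi$ descends to an ample real class, so it is represented by an orbifold K\"ahler form. By the equivariant Darboux theorem, each orbifold point has a neighborhood which is a standard ball modulo a finite subgroup of $SU(2)$. Replace this neighborhood by a suitably scaled copy of the Milnor fiber. The Milnor fiber is a Liouville filling of the same contact link with $c_1=0$. It contains an ADE configuration of Lagrangian spheres, and it is diffeomorphic relative to the boundary to the minimal resolution; see \cite{OO}.

We obtain a symplectic form $\omega'$ on $V$ with $k$ Lagrangian spheres in $V\setminus D$, whose intersection matrix is minus a Cartan matrix. The links are rational homology spheres, so a real class of degree two is determined by its restrictions to the pieces. Hence $[\omega']$ is dual to $\Xi$ and $c_1$ is dual to $D$. Make $D$ orthogonal by an isotopy near its nodes. By Lemma~\ref{lem:exact} and Theorem~\ref{thm:pairs}(iii), the resulting pair is symplectomorphic to $(\bar K,D,\bar\omega)$.
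\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

\begin{proof}
Let $\tau_i$ be a Dehn twist in $S_i$ with support in $\inte K_P$. Choose the triangles $Q_v$ and the domains $P^-\subset P\subset P^+$ of Theorem~\ref{thm:windows} so that the supports miss each $K_{Q_v}$ and lie in $\inte K_{P^-}$. Each $\tau_i$ is a compactly supported graded symplectomorphism preserving the preimages of all these sets. By transport of Floer data it acts on their filtered Floer cohomologies, commuting with restriction and with the exact sequences of windows. Put
\[
 \Theta=\sum_{i=1}^k(1-\tau_i).
\]

\emph{Step 1. The action at the vertices.}
The tropical marking over $Q_v$ is defined by local Floer cohomology in a neighborhood of $K_{Q_v}$, where $\tau_i$ is the identity. So $\tau_i$ carries a marked chart to a marked chart. By \eqref{eq:marking} it multiplies the two torus coordinates by functions $1+o(1)$. It preserves the bracket, so its action on polyvector fields is induced by this change of coordinates. Hence there is $q<1$ such that $\|\Theta\|\leq q$ on every $\cF^*(Q_v)$.

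By Theorem~\ref{thm:windows}(i), the window cohomology of $Q_v$ is a quotient of two balls, so $\Theta$ is nilpotent on it. By Theorem~\ref{thm:windows}(ii), $\Theta$ is nilpotent on $H^1(C_I(P))$ for every finite window $I$. An element of
\begin{equation}\label{eq:torsion}
 \ker\bigl(H^2(C_\delta(P))\to\cF^2(P)\bigr)
\end{equation}
is the connecting image of a class in $H^1(C_{[\delta,t)}(P))$ for some $t$. It is therefore killed by a power of $\Theta$.

\medskip\noindent
\emph{Step 2. The action on the constant orbits.}
Let $\eta_i\in H^2(K_{P^+};\kk)$ be dual to $S_i$, and let $H$ be the span of the $\eta_i$. By the Picard--Lefschetz formula, $\Theta$ acts on $H$ by the matrix $-(S_i\cdot S_j)$, which is invertible. For small $\delta$, Theorem~\ref{thm:windows}(iii) and restriction to $P$ give a map
\[
 \iota:H\longrightarrow H^2(C_{[0,\delta)}(P)),\qquad\eta\longmapsto(\eta\otimes1)|_P .
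\]
It commutes with $\Theta$, since the injection in that theorem is canonical. It is injective, as one sees by restricting further to $P^-$. By Theorem~\ref{thm:windows}(i), each $\iota(\eta_i)$ lifts to a class $w_i\in H^2(C_\delta(P))$.

\medskip\noindent
\emph{Step 3. Independent classes in $Z_P$.}
Write $\Sigma_P(\Theta^jw_i)=a_{ij}\Pi$. The norm on $A$ is computed at the vertices, so $\|a_{ij}\|\leq q^je^\delta$ by Step~1. Fix $j$ so large that every $a_{ij}s_P$ is represented in $H^2(C_0(P))$, and subtract such a representative from $\Theta^jw_i$. The resulting class $w_i'\in H^2(C_\delta(P))$ maps into $Z_P$, and its window class is $\iota(\Theta^j\eta_i)$.

Suppose that the images of the $w_i'$ in $Z_P$ satisfy a linear relation, with coefficients $c_i$ normalized so that $\max|c_i|=1$. Then $\sum c_iw_i'$ lies in \eqref{eq:torsion}, so it is killed by some $\Theta^l$. Passing to the window $[0,\delta)$ gives
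\[
 \iota\Bigl(\Theta^{j+l}\sum_i\bar c_i\eta_i\Bigr)=0,
\]
where $\bar c_i\in\kk$ is the residue of $c_i$. This contradicts Step~2. So $\dim Z_P\geq k$.
\end{proof}

\section{Tropicalization of the exceptional curves}\label{sec:curves}

In this section we extend scalars from $\Lambda$ to the algebraically closed Novikov field over $\bar\kk$, without changing notation. The analytic statements above persist, since completed tensor product with a field extension is exact. Let $E$ be the lattice of divisors on $W$ supported on the exceptional curves.

\begin{theorem}\label{thm:upper}
There is an isometric embedding $c:E\to\cN_s$ whose cokernel is torsion-free.
\end{theorem}

We use the $\Lambda$-affine structure of Kontsevich and Soibelman \cite{KS}. Pairings of the kind which appears below are studied in \cite{Rud}.

\subsection{Line bundles and their leading terms}

Let $O$ be the interior of the almost toric base $P'$. We consider four sheaves on $O$. Let $\cA$ be the direct image, from the regular locus, of the sheaf of integral affine functions. Put $\cM=\cA/\bR$; this is the direct image of the local system $H_1(L;\bZ)$. Put $\cG=p'_*\cO^\times$, and let $\cU\subset\cG$ consist of the functions with $|f-1|<1$ everywhere. The residue characteristic is zero, so $\cU$ is a sheaf of $\bQ$-vector spaces.

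\begin{lemma}\label{lem:units}
There is an exact sequence of sheaves
\[
 1\longrightarrow\cU\longrightarrow\cG\longrightarrow\cA\times\bar\kk^\times\longrightarrow1,
\]
and $Z\mapsto\cO(Z)$ defines a surjection $E\to H^1_c(O,\cG)$.
\end{lemma}

\begin{proof}
A unit over a regular convex polytope has the form $\lambda\chi_a(1+o(1))$, with $\lambda\in\bar\kk^\times$. By \eqref{eq:marking}, the pair $(a,\lambda)$ does not depend on the marked chart. This defines the map, and proves exactness over the regular locus.

At a node, $\cA$ is generated by the constants and $x_3$. The unit $z_3$ of Theorem~\ref{thm:node} has leading term $(x_3,1)$ at a vertex, hence on the whole punctured triangle. This gives surjectivity. A unit on a nodal triangle with trivial leading term satisfies $\|f-1\|_v<1$ at the vertices, so $\|f-1\|<1$ by Theorem~\ref{thm:polygon}(i). This identifies the kernel.

Every line bundle on $W$ is trivial over small rectangles, by \cite[Theorem~3.25]{vdP}, and over nodal triangles, by Theorem~\ref{thm:node}. So $H^1_c(O,\cG)$ classifies line bundles $\cL$ on $W$ with a trivialization $\sigma$ over a neighborhood of $\partial P'$. For $Z\in E$, the bundle $\cO(Z)$ with its canonical section is such a pair.

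Conversely, given $(\cL,\sigma)$, let $\mathcal R=(\rho_*\cL)^{**}$. By the extension property following Theorem~\ref{thm:polygon}, the sections $\sigma$ and $\sigma^{-1}$ over $U_\partial$ extend to sections of $\mathcal R$ and $\mathcal R^*$ on $X$. Their product is $1$. So $\sigma$ extends to a meromorphic section of $\cL$ whose divisor $Z$ lies in $E$. Thus $(\cL,\sigma)$ is the image of $Z$.
\end{proof}

Poincar\'e duality on the oriented fibers identifies $\cM$ with $R^1\pi'_*\bZ$, including at the nodes. The other nonzero direct images are the constant sheaves $R^0\pi'_*\bZ$ and $R^2\pi'_*\bZ$. None of the three has sections with compact support in $O$. In the Leray spectral sequence for $H^2_c(\inte K_P;\bZ)=H_2(K_P;\bZ)$, the term $H^2_c(O,\bZ)$ is generated by $[L]$. Therefore
\[
 H^1_c(O,\cM)\simeq\cN_s .
\]
The spectral sequence is multiplicative. So, up to a universal sign, the intersection form on $\cN_s$ is the cup product formed with $\det:\cM\otimes\cM\to\bZ$. We define $c$ as the composite
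\[
 E\longrightarrow H^1_c(O,\cG)\longrightarrow H^1_c(O,\cA)\longrightarrow H^1_c(O,\cM)=\cN_s .
\]

\subsection{Proof of Theorem~\ref{thm:upper}}

\begin{proof}
\emph{Step 1. Intersection numbers.}
Let $Z\in E$. Choose trivializations $\sigma_j$ of $\cO(Z)$ over the members $O_j$ of a finite open cover of $O$. We take $O_0$ to be a boundary collar, with $\sigma_0$ the canonical section. We take the other $O_j$ relatively compact, and let each node lie in only one member. Then $-\log|\sigma_j/\sigma_k|=a_{jk}\circ p'$ for a cocycle $a_{jk}$ in $\cA$.

A partition of unity gives smooth functions $\varphi^{(j)}$ on $O_j$, vanishing near the nodes and the boundary, with $\varphi^{(j)}-\varphi^{(k)}=a_{jk}$. The rule $-\log\|\sigma_j\|=\varphi^{(j)}\circ p'$ defines a smooth metric on $\cO(Z)$ in the sense of Chambert-Loir and Ducros \cite{CLD}. Its first Chern form is the pullback of $d'd''\varphi$. This form is independent of $j$, and is supported over a compact part of the regular locus. Do the same for a second divisor $Z'$, obtaining functions $\varphi'$.

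On the boundaryless space over $O$, the Poincar\'e--Lelong formula \cite[Th\'eor\`eme~4.6.5]{CLD} gives
\[
 c_1(\cO(Z'))=\delta_{Z'}-d'd''[\log\|1\|],
\]
and $\log\|1\|$ has compact support. Pair this with the closed form $c_1(\cO(Z))$. The integral of a first Chern form over a projective curve is the degree \cite[Proposition~6.4.3]{CLD}, so $Z\cdot Z'=\int c_1(\cO(Z))\wedge c_1(\cO(Z'))$. In a marked chart $p'$ is the standard tropicalization, so the integral can be computed on the base. With subscripts denoting partial derivatives in oriented integral affine coordinates,
\[
 Z\cdot Z'=\int_O\bigl(\varphi_{11}\varphi'_{22}+\varphi_{22}\varphi'_{11}-2\varphi_{12}\varphi'_{12}\bigr)\,dx_1\,dx_2
 =\int_O\bigl(d\varphi_1\wedge d\varphi'_2-d\varphi_2\wedge d\varphi'_1\bigr).
\]
The $\cM\otimes\bR$-valued one-form $(d\varphi_1,d\varphi_2)$ is, up to sign, a de Rham representative of $c(Z)$. So the last integral is the cup product, and $Z\cdot Z'=\pm\,c(Z)\cdot c(Z')$ with a fixed sign. Both lattices are negative definite, so the sign is positive. In particular $c$ is injective.

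\medskip\noindent
\emph{Step 2. Primitivity.}
Suppose that $\alpha\in\cN_s$ satisfies $n\alpha=c(Z)$ for some $n>0$. Since $O$ is an open disk, there is an exact sequence
\[
 0\longrightarrow H^1_c(O,\cA)\longrightarrow H^1_c(O,\cM)\longrightarrow H^2_c(O,\bR)=\bR ,
\]
and $H^1_c(O,\bar\kk^\times)=0$. The image of $\alpha$ in $\bR$ is torsion, hence zero. So $\alpha$ lies in the subgroup $H^1_c(O,\cA)=H^1_c(O,\cA\times\bar\kk^\times)$.

By Lemma~\ref{lem:units}, the obstruction to lifting $\alpha$ to $H^1_c(O,\cG)$ lies in the $\bQ$-vector space $H^2_c(O,\cU)$. It is killed by $n$, so it vanishes. By the same lemma, the lift comes from $E$.
\end{proof}

\section{Global reconstruction}\label{sec:global}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:replace} gives $(T)_0$ and $(T)_1$. The surface $Y$ is smooth over $B_\reg$, and by Theorem~\ref{thm:resolution} its singularities are Du Val. The maps $\rho$ over the chosen polygons glue with the identity over their complement. They identify $Y'$ with the minimal resolution $\widetilde Y$.

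For (i), the exceptional curves have square $-2$, so $c(E)\subset\bZ\Phi_s$. By Theorems~\ref{thm:resolution} and~\ref{thm:lower},
\[
 \rk E=\dim Z_P\geq\rk\Phi_s .
\]
So $c(E)$ has finite index in $\bZ\Phi_s$. By Theorem~\ref{thm:upper} it is primitive, and hence $c(E)=\bZ\Phi_s$. Thus $c$ identifies the vectors of square $-2$ in $E$ with $\Phi_s$. The exceptional curves are a system of simple roots for these vectors, which proves (i).

For (ii), Theorem~\ref{thm:resolution} gives the isomorphism on each singular polygon. It remains to make the choices compatible. Let $Q\subset P$ be polygons in $\cP$ about $s$. A replacement over $Q$ is also a replacement over $P$. Using it for both, naturality of \eqref{eq:ss} identifies the restriction $Z_P\to Z_Q$ with
\[
 H^1(\widetilde Y_P,\cT)\longrightarrow H^1(\widetilde Y_Q,\cT).
\]
This map is bijective, because both sides are the sections of the same skyscraper sheaf at the singular points over $s$. It follows that restriction is also a bijection between the lifts of $\Pi$ over $P$ and over $Q$.

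Any two polygons about $s$ contain a third. We may therefore choose $s_P$ and the isomorphism $Z_P\simeq H^1(\widetilde Y_P,\cT)$ for one polygon, and transport them to all the others. The transported isomorphisms remain linear over the algebras of functions, since $A_P$ surjects onto every finite-length quotient of $A_Q$. On a regular polytope, both $Z_P$ and $H^1(\widetilde Y_P,\cT)$ restrict to zero. This proves (ii).

For (iii), the first three conditions are equivalent by (i) and (ii). A Lagrangian sphere in $K_P$ has self-intersection $-2$, so it gives an element of $\Phi_s$. The converse is Lemma~\ref{lem:spheres}. Finally, $(T)_2$ gives $b_2(K_P)\leq1$. Since $[L]$ is nonzero in rational homology \cite[Lemma~8.3]{G}, the lattice $\cN_s$ then vanishes.
\end{proof}

\subsection{Kodaira fibers}

\begin{proof}[Proof of Corollary~\ref{cor:K3}]
The standing hypotheses are verified in \cite[\S5.4]{G}. We check $(G_\partial)$ and $\Grad$ at an arbitrary singular fiber; a K3 surface has no multiple fibers.

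Let $u$ be a holomorphic coordinate centered at $s$, and write the holomorphic symplectic form as $du\wedge\eta_u$. By \cite{Kod}, the periods of $\eta_u$ have a basis $\varpi,\tau\varpi$ of the following form. For some $0<\beta\leq1$, the function $u^{1-\beta}\varpi$ is holomorphic in a root of $u$ and nonzero at the origin. If the monodromy is finite, then $\tau$ is holomorphic in a root of $u$, with limit in the upper half-plane. Otherwise $\tau=\frac n{2\pi i}\log u$ plus a holomorphic function, with $n>0$. Put
\[
 z=\int_0\varpi\,du,\qquad z'=\int_0\tau\varpi\,du .
\]
Then $(\Rea z,\Rea z')$ are action coordinates on which the monodromy acts linearly. Their Euler field $\mathcal E$ satisfies $dz(\mathcal E)=z+iy$ with $y$ real, where
\[
 y\,\Ima\tau=\Rea(\tau z-z')=\Rea\int_0z\,d\tau .
\]
In both cases the right side is negligible compared with $|z|\Ima\tau$ as $u\to0$. So $du(\mathcal E)/u$ tends to $1/\beta$. Thus $\mathcal E$ is transverse to small circles, and its backward flow converges to $s$.

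Along the lift of a small circle, the angle of $(\Rea z,\Rea z')$ is strictly monotone. It is unbounded in both directions, since $\Rea z$ keeps changing sign. A punctured neighborhood of $s$ is therefore a neighborhood of the apex in the quotient of the universal cover of $\bR^2\setminus\{0\}$ by a lift of the monodromy.

If the monodromy is finite, lift the boundary of an invariant convex lattice polygon containing the origin in its interior. Otherwise the monodromy is $\pm$ a shear by $n$ along the first axis, and this axis divides the cone into half-planes. In each half-plane take the broken line through $(a,0)$, $(0,1)$ and $(-a,0)$, where $a$ is an integer with $2a>n$. At a vertex on the axis, the determinant of the incoming and outgoing directions is at least $2a-n>0$. In either case we obtain a locally convex polygon transverse to $\mathcal E$. Truncating corners as in \cite[\S5.4]{G} makes it Delzant with at least three edges. A small dilate then satisfies $(G_\partial)$ and $\Grad$.

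The space $K_P$ retracts onto the singular fiber. So $H_2(K_P;\bZ)$ is free on the components of that fiber, and $[L]$ is their sum with multiplicities. By Kodaira's classification, $\cN_s$ is zero for $I_1$ and $II$, and otherwise it is the irreducible root lattice in the table. The corollary now follows from Theorems~\ref{thm:main} and~\ref{thm:convex}.
\end{proof}

\begin{remark}[Limits of the result]\label{rem:limits}
The geometric hypotheses cannot simply be omitted from Theorem~\ref{thm:main}. Take an almost toric K3 surface and a small regular Delzant triangle $R$ in its base, and collapse $B\setminus\inte R$ to a point $s$. The resulting fibration has one singular value. The complements $Q$ of the interiors of smaller homothetic triangles $R'$ form a neighborhood basis of $s$. By \eqref{eq:ss} for the original fibration, $\cF^0(Q)=\Gamma(Y'_Q,\cO)$. Each such function extends over $R'$ by \cite[Theorem~6(iii)]{G}, hence to the proper surface $Y'$. So $\cF^0(Q)$ is finite-dimensional, and its spectrum is not a surface.

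The isomorphism in Theorem~\ref{thm:main}(ii) involves choices on the summand $Z_P$, and we do not claim that it is canonical. We also do not address the question in \cite[Remark~9.6]{G} of whether the Floer algebra of a single singular fiber is affinoid.
\end{remark}

\end{document}
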